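\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\def\QQ{\mathbb Q}\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}
\def\A{\mathfrak A}\def\SG{\mathfrak S}\def\GG{\mathcal G}\def\M{\mathcal M}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Cr}{Cr}\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title[Finite subgroups of Cremona group of rank 3]{Finite subgroups of Cremona group of rank 3 over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

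\begin{abstract}
For every $d\geqslant2$ we find the largest order of a finite subgroup of the Cremona group of rank three over a number field of degree at most $d$. For arbitrary geometrically rationally connected threefolds we do this for every $d\geqslant1$. Over $\QQ$ the answer is $82\,944$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Minkowski bounded the orders of finite subgroups of $\GL_n(\QQ)$, and Schur extended his theorem to number fields. Serre~\cite{Se} found a counterpart of these results for the Cremona group $\Cr_2(K)$ and asked what happens in higher rank. Prokhorov and Shramov~\cite{PS1} proved that bounds exist, without computing them. The largest finite subgroup of $\Cr_2(\QQ)$ has order $432$ by~\cite{Ab}. In dimension three an explicit bound was obtained by Zaitsev.

\begin{theorem}[{\cite[Theorem 1.4]{Za}}]\label{th:Za}
Let $X$ be a geometrically rationally connected threefold over $\QQ$ with a $\QQ$-point. Then finite subgroups of $\Bir(X)$ have order at most $24\,103\,053\,950\,976\,000$.
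\end{theorem}

We remove the rational point, allow any number field, and obtain the optimal constant. For a field $K$ of characteristic $0$, let $d(K)$ be the degree of its largest subfield that is abelian over $\QQ$. Thus $d(K)\leqslant[K:\QQ]$. Put
$$w_d=\max\{n\mid\varphi(n)\leqslant2d\}.$$

\begin{theorem}\label{th:main}
Let $d\geqslant2$, and let $K$ be a field of characteristic $0$ with $d(K)\leqslant d$. Let $X$ be a geometrically rationally connected threefold over $K$. If $\sqrt5\in K$ and $d\leqslant3$, assume that the field $K(X)$ is formally real. Then every finite subgroup $G\subset\Bir(X)$ satisfies
$$|G|\leqslant48\,w_d^3.$$
\end{theorem}

\begin{cor}\label{cor:main}
Let $K$ range over number fields of degree at most $d$.
\begin{enumerate}
\item For every $d\geqslant2$, the largest order of a finite subgroup of $\Cr_3(K)$ equals $48w_d^3$. For $d=2,3,4$ this is $82\,944$, $279\,936$ and $1\,296\,000$.
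\item The largest order of a finite subgroup of $\Bir(X)$, where $X$ is a geometrically rationally connected threefold over $K$, equals $82\,944$ for $d=1$, equals $1\,296\,000$ for $d=2,3$, and equals $48w_d^3$ for $d\geqslant4$.
\end{enumerate}
\end{cor}

All these values are attained by wreath products acting on the cube of a conic. The same examples give the exact maximum for $\Cr_3(K)$ over some individual fields: it is $82\,944$ for $\QQ(\sqrt{-1})$, $\QQ(\sqrt{-3})$ and $\QQ(\sqrt3)$, and $1\,296\,000$ for $\QQ(\xi_5)$. Our extremal threefold over $\QQ$ has no real points, so we do not claim that $82\,944$ is attained in $\Cr_3(\QQ)$.

As in~\cite{PS2,Za}, we run the equivariant minimal model program and study stabilizers of singular points. To make the estimates sharp we adapt an argument of Zhuang~\cite{Zh} from K-stability. It shows that, for a large group, anticanonical sections have small orders of vanishing on average. Together with Alexeev's method~\cite{Al}, this bounds the stabilizers by small determinants that do not depend on the field. We also use group actions on dual complexes, as Loginov does for abelian groups in~\cite{Lo}.

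Section~\ref{s:lin} deals with linear groups, and Section~\ref{s:fib} with surfaces and fibrations. In Section~\ref{s:large} we derive geometric consequences of the inequality $|G|>48w_d^3$. Non-Gorenstein Fano threefolds are excluded in Section~\ref{s:nonG}. In Section~\ref{s:G} we exclude the Gorenstein ones and finish the proofs. Appendix~\ref{s:app} contains estimates for the Euler function $\varphi$.

We write $\xi_n$ for a primitive $n$-th root of unity, $\mu_n$ for the cyclic group of order $n$, and $\overline X$ for $X\otimes\overline K$. The groups $\A_4$, $\SG_4$, $\A_5$ are called polyhedral. For a divisor $E$ over $X$, we write $v_E$ for its valuation and $a(E)$ for its log discrepancy. We may and do assume that $K$ is finitely generated and $\overline K\subset\CC$.

\section{Bounds for linear groups}\label{s:lin}

Fix $d$, $K$ and $X$ as in Theorem~\ref{th:main}. Put $U_h=\max\{n\mid\varphi(n)\leqslant hd\}$ and $w=w_d=U_2$. By Lemma~\ref{l:U},
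\begin{equation}\label{e:U}
U_1\leqslant w/2,\quad U_3\leqslant2w,\quad U_4\leqslant2.6w,\quad U_6\leqslant5.2w,\quad U_{12}\leqslant14w.
\end{equation}
Also $w\geqslant12$, and $w\geqslant30$ if $d\geqslant4$. We use these inequalities without reference.

For a field $L$, let $u(L)$ be the number of its roots of unity, let $w(L)$ be the largest $n$ with $\xi_n+\xi_n^{-1}\in L$, and put $c(L)=\max\{60,2w(L)\}$. Write $u=u(K)$. If $d(L)\leqslant hd$, for instance if $[L:K]\leqslant h$, then $u(L)\leqslant U_h$ and $w(L)\leqslant U_{2h}$. If moreover $u(L)>2$, then the largest abelian subfield of $L$ is imaginary, so $w(L)\leqslant U_h$.

Call a field $L\supset K$ \emph{admissible} if $K$ is algebraically closed in $L$ and, in the case $\sqrt5\in K$, $d\leqslant3$, the field $L$ is formally real. Fields between $K$ and $K(X)$ are admissible, and so are purely transcendental extensions of $K$.

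\begin{lemma}\label{l:conic}
A finite group acting faithfully on a smooth conic $C$ over $L$ is polyhedral, or is cyclic or dihedral of order at most $2w(L)$. If $L(C)$ is admissible, its order is at most $2w$.
\end{lemma}

\begin{proof}
An element of order $n$ has trace $1+\xi_n+\xi_n^{-1}$ on $H^0(C,T_C)$. If $\A_5$ acts, then $\sqrt5\in L$, and this representation comes from an absolutely irreducible one over $\QQ(\sqrt5)$. The conic is given by the invariant quadratic form, which is totally definite, so $L(C)$ is not formally real. If $L(C)$ is admissible, this forces $d\geqslant4$ and $60\leqslant2w$.
\end{proof}

For a real vector $v$, let $\|v\|$ be the larger of the sum of its positive entries and the absolute value of the sum of its negative entries. Schinzel's inequality~\cite{Sc} states that
\begin{equation}\label{e:det}
|\det(v_1,\dots,v_s)|\leqslant\|v_1\|\cdots\|v_s\|.
\end{equation}

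A complex representation of a finite group $F$ is a direct sum of \emph{blocks}: subspaces permuted by $F$, each primitive for its stabilizer. The list of their dimensions is called the \emph{type}. Let $s$ be the number of blocks, let $Z\subset F$ be the subgroup acting by scalars on each block, and let $\bar Z\subset\bar F$ be the projective images. Suppose that $F$ preserves a hypersurface of degree $b$ that is not preserved by any subtorus of positive dimension of the projective torus of block scalars. Applying~\eqref{e:det} to differences of the multidegrees in its equation, we get
\begin{equation}\label{e:b}
|\bar Z|\leqslant b^{s-1}.
\end{equation}

We use the following facts on primitive finite subgroups of $\PGL_n(\CC)$, see~\cite[\S8.5]{Fe}. For $n=2$ they are polyhedral. For $n=3$ they are $\A_5$, $\A_6$, $\mathrm{PSL}_2(7)$ and subgroups of the Hessian group of order $216$. For $n=4$ their order is at most $5760$, except for $\A_5\wr\mu_2$, $\mu_2^4.\SG_6$ and $\PSp_4(3)$, of orders $7200$, $11\,520$ and $25\,920$. For $n=5$ their order is at most $3000$, except for $\PSp_4(3)$.

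\begin{lemma}\label{l:lin}
Let $F\subset\GL_n(K)$ be a finite subgroup.
\begin{enumerate}
\item If $n=4$, then $|\bar F|\leqslant6w^3$, or $\bar F$ is $\mu_2^4.\SG_6$ or $\PSp_4(3)$.
\item Let $n=5$, and let $F$ preserve a geometrically rationally connected hypersurface of degree $b\geqslant2$ with admissible function field. Then one of the following holds:
\begin{enumerate}
\item $|\bar F|\leqslant4bw^3$;
\item $F$ acts on a block of dimension $4$ or $5$ with projective image $\A_5\wr\mu_2$, $\mu_2^4.\SG_6$ or $\PSp_4(3)$;
\item there are five blocks, permuted by $\A_5$ or $\SG_5$, and $|\bar Z|\leqslant b^4$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
The characters of $Z$ on the blocks form Galois orbits. The characters in an orbit of length $h$ have a common kernel, of index at most $U_h$. If one of the characters is $K$-valued, we divide by it and get $|\bar Z|\leqslant(w/2)^{s-1}$. If in addition some character is not $K$-valued, we get $|\bar Z|\leqslant2(w/2)^{s-2}$. If none is $K$-valued, the orbit lengths are $(2)$, $(2,2)$, $(4)$ for $n=4$ and $(2,3)$, $(5)$ for $n=5$. Then $|\bar Z|$ is at most $w$, $w^2$, $2.6w$ and $2w^2$, $5.2w$, respectively.

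Suppose that there are $t$ two-dimensional blocks. The subgroup preserving all blocks acts on the corresponding $t$ lines through a group of order at most $(2w)^t$. Indeed, if the image on one line is $\A_5$, then either this block is defined over $K$ and Lemma~\ref{l:conic} applies, or a Galois conjugate of it is isomorphic to a second block. In the latter case the whole image has order $60$.

(1) For the types $(3,1)$, $(2,1,1)$, $(1^4)$ we get $|\bar F|\leqslant180w$, $30w^2$, $3w^3$. For the type $(2,2)$ we get $4w^3$ if the characters are $K$-valued, and $120w$ otherwise. The primitive case follows from the list above.

(2) The case $s=1$ also follows from the list. Suppose that the equation is homogeneous in each block. Being irreducible, it defines a geometrically rational hypersurface of dimension $4-s\geqslant1$ in the product of the projectivized blocks. If $s=2$, then $|\bar F|\leqslant12w^2\cdot w/2$ by Corollary~\ref{c:surf}(1), whose proof does not use this lemma. If $s=3$, then $|\bar F|\leqslant120(w/2)^2$.

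Otherwise $\bar Z$ is killed by a nontrivial character of the block torus with exponents of absolute value at most $b$. Together with the first paragraph, this gives $|\bar Z|\leqslant b(w/2)^{s-2}$. So (a) holds as soon as $|F/Z|$ is at most $4w^3$, $8w^2$, $16w$, $32$ for $s=2,3,4,5$, respectively. For the types $(3,1,1)$, $(2,2,1)$, $(2,1^3)$ this order is at most $720$, $8w^2$, $12w$. For the type $(3,2)$ it is at most $216\cdot2w$, or $360\cdot2w$ if $\A_6$ occurs; the latter requires $\sqrt5,\xi_3\in K$, so $w\geqslant30$. The type $(4,1)$ gives (a) or (b). For the type $(1^5)$ we get (a) unless $F/Z\supset\A_5$. Then $F/Z$ is irreducible on the rational characters of the projective torus, and~\eqref{e:b} gives (c).
\end{proof}

\section{$G$-Mori fiber spaces with base of positive dimension}\label{s:fib}

We treat surfaces along the lines of~\cite{Se}.

\begin{lemma}\label{l:surf}
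Let $S$ be a geometrically rational surface over a field $L$ with $d(L)\leqslant hd$, and let $F\subset\Bir(S)$ be finite. Then either
$$|F|\leqslant\max\{648,\,12w(L)^2,\,12U_{6h}\},$$
or a subgroup of index at most $2$ in $F$ is an extension of two groups acting on conics whose function fields lie between $L$ and $L(S)$. If $S$ is a form of $\PP^2$ and $F\subset\Aut(S)$, then
$$|F|\leqslant\max\{360,\,u(L)c(L),\,6w(L)^2,\,12U_{6h}\}.$$
\end{lemma}

\begin{proof}
We may assume that $S$ is an $F$-conic bundle, which gives the second alternative, or an $F$-minimal del Pezzo surface. In degree at most $5$ we have $|F|\leqslant648$ by~\cite[Chapters 8, 9]{Do}. In degree $8$, either $S$ is a product of two conics, or the Galois group swaps the rulings. In the latter case a subgroup of index at most $2$ acts faithfully on a conic over a quadratic extension, so $|F|\leqslant\max\{120,4U_{4h}\}$.

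In degree $6$, the group $F$ is an extension of $W\subset\GL_2(\ZZ)$ by a subgroup $\mu_a\times\mu_b$, $a\mid b$, of a two-dimensional $L$-torus. The image $\Delta\subset\GL_2(\ZZ)$ of the Galois group commutes with $W$ and is scalar modulo $a$. If $W$ is non-abelian or $a\geqslant3$, then $\Delta\subset\{\pm1\}$. So $b\leqslant w(L)$ and $|F|\leqslant|W|w(L)^2$, where $|W|\leqslant12$. Otherwise $a|W|\leqslant12$, and $b\leqslant U_{6h}$ because $\xi_b$ lies in the splitting field and $|\Delta^{\mathrm{ab}}|\leqslant6$.

In degree $9$, a primitive group has order at most $360$. A nontrivial reducible group has one or three isolated fixed points. An irreducible imprimitive group has a unique invariant triangle unless $|F|\leqslant36$, since it acts faithfully on the vertices of any two such triangles. A fixed $L$-point gives $F\subset\GL_2(L)$. A triangle defined over $L$ leads to degree $6$ with $|W|\leqslant6$.
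\end{proof}

\begin{cor}\label{c:surf}
In the notation of Lemma~\ref{l:surf} the following holds.
\begin{enumerate}
\item If $L(S)$ is admissible, then $|F|\leqslant12w^2$. If moreover $F$ acts biregularly on a form of a plane, a quadric or a rational scroll, then $|F|\leqslant8w^2$.
\item If $h\leqslant2$ and $F$ acts biregularly on a form of $\PP^2$, then $|F|\leqslant41w^2$.
\item If $h=1$, then $u(L)|F|\leqslant48w^3$.
\item If $h\leqslant2$ and $F$ has no subquotient $\A_4\times\A_4$, then $u(L)|F|\leqslant24w^3$.
\end{enumerate}
\end{cor}

\begin{proof}
The first three assertions follow from Lemmas~\ref{l:conic} and~\ref{l:surf}. An extension of two polyhedral groups contains $\A_4\times\A_4$, so in (4) the second alternative gives $|F|\leqslant4w(L)c(L)$. If $u(L)>2$, then $u(L),w(L)\leqslant w$ and $|F|\leqslant24w^2$. If $u(L)=2$, then $w(L)\leqslant2.6w$ and $|F|\leqslant82w^2$.
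\end{proof}

\begin{lemma}\label{l:fib}
Suppose that a finite group $G\subset\Bir(X)$ preserves a dominant rational map from $X$ to a curve or a surface whose general fibers have uniruled components. Then $|G|\leqslant24w^3$.
\end{lemma}

\begin{proof}
After passing to the relative maximal rationally connected quotient, the base and the generic fiber are a conic and a geometrically rational surface, in some order. Their function fields are admissible, so $|G|\leqslant2w\cdot12w^2$.
\end{proof}

\section{Fano threefolds with large groups}\label{s:large}

From now until the proof of Theorem~\ref{th:main}, we assume that $G\subset\Bir(X)$ is finite and
\begin{equation}\label{e:big}
|G|>48w^3\geqslant82\,944.
\end{equation}
Put $\GG=G\times\Gal(\overline K/K)$. By the equivariant minimal model program~\cite{Pr5} and Lemma~\ref{l:fib}, we may assume that $X$ is a \emph{Fano model}: a terminal Fano threefold on which $G$ acts, with $\Cl(\overline X)^{\GG}$ of rank $1$. The results below hold for every Fano model.

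\begin{lemma}\label{l:inv}
\begin{enumerate}
\item No proper irreducible rationally connected subvariety of $\overline X$ is $\GG$-invariant.
\item Let $E$ be a geometrically rational divisor over $X$, defined over a field $L$ with $d(L)\leqslant2d$. If a subgroup of index at most $2$ in $G$ preserves $E$, then its image in $\Bir(E)$ has a subquotient $\A_4\times\A_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite group acting trivially on $E$ acts faithfully on the normal line, so it has order at most $u(L)$. Thus (2) follows from Corollary~\ref{c:surf}(4). A subvariety as in (1) yields a $\GG$-invariant rational divisor over $\overline X$, which contradicts Corollary~\ref{c:surf}(3). For a curve, blow it up. For a point, take an equivariant plt blow-up: the construction of~\cite[Lemma 1]{Xu} works equivariantly over any field of characteristic $0$, and extracts a geometrically irreducible surface of Fano type.
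\end{proof}

The next proof follows Zhuang's construction of the minimal destabilizing center~\cite[\S3]{Zh}. For assertion (2) compare~\cite{FO}.

\begin{lemma}\label{l:delta}
Let $E$ be a divisor over $\overline X$.
\begin{enumerate}
\item For every basis $s_1,\dots,s_n$ of a $\GG$-invariant subspace of $H^0(\overline X,-mK_X)$, one has $\sum v_E(s_i)\leqslant mn\,a(E)$.
\item For every nonzero $s\in H^0(\overline X,-K_X)$, one has $v_E(s)\leqslant4a(E)$.
\item No $\GG$-invariant effective integral divisor is numerically $-\lambda K_X$ with $0<\lambda<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
To a basis attach the divisor $D=\frac1{mn}\sum\operatorname{div}(s_i)$. Let $\delta$ be the smallest log canonical threshold of these divisors; it exists since thresholds take finitely many values in a family. Suppose that $\delta<1$. Call $E$ \emph{optimal} if it is a log canonical place of some $(\overline X,\delta D)$.

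The number $v_E(D)$ is maximal when the basis is compatible with the filtration given by $v_E$, and two filtrations have a common compatible basis. So any two optimal divisors are log canonical places of one log canonical pair $(\overline X,\delta D)$. Since $-(K_X+\delta D)$ is ample, this pair has a unique minimal log canonical center~\cite[\S6]{Am}. Hence there is a unique minimal element among the centers of all optimal divisors. It is $\GG$-invariant. It is of Fano type by subadjunction, hence rationally connected. This contradicts Lemma~\ref{l:inv} and proves (1).

For (2), filter $H^0(\overline X,-mK_X)$ by divisibility by powers of $s$. The average exponent of $s$ in a compatible basis is asymptotic to $m/4$. For (3), apply (1) to the equation of a multiple of the divisor.
\end{proof}

\begin{propos}\label{p:anti}
The linear system $|-K_X|$ has no $\GG$-invariant member.
\end{propos}

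\begin{proof}
Let $S$ be such a member. The pair $(X,S)$ is log canonical by Lemma~\ref{l:delta}, and $K_X+S\sim0$. As $X$ is geometrically rationally connected, the dual complex of $(\overline X,\overline S)$ is a point, an interval or a two-sphere, see~\cite[\S33]{KX} and~\cite[Proposition 5.5]{FMM}. We realize it on an equivariant log resolution. The group $\GG$ acts on it through a finite group, and the barycenter of each cell corresponds to a divisor over $\overline X$.

If the complex is a point, then $S$ is a K3 surface with Du Val singularities. Finite symplectic groups have order at most $960$ by~\cite{Mu}. Taking into account the normal line and the $2$-form, we get $|G|\leqslant960u^2$, contrary to~\eqref{e:big}.

If it is an interval, a subgroup of index at most $2$ in $\GG$ fixes an endpoint. This endpoint is a rational surface with an invariant curve of genus one. Modulo a cyclic normal subgroup, the group acting on it has an abelian normal subgroup with cyclic quotient. This contradicts Lemma~\ref{l:inv}(2).

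Let the complex be a sphere. Then all log canonical places are rational surfaces, and the action of $\GG$ is conjugate to an orthogonal one. The kernel $A\subset G$ of the action fixes each zero-dimensional stratum and the three divisors through it. So $A$ is abelian of rank at most $3$. If the image of $\GG$ in $\mathrm O(3)$ is reducible, a subgroup of index at most $2$ fixes a barycenter. The stabilizer in $G$ is an extension of a cyclic or dihedral group by $A$, which again contradicts Lemma~\ref{l:inv}(2). So the image is irreducible, and one of the two commuting factors of $\GG$ maps into $\{\pm1\}$.

Suppose that this factor is $G$. Every irreducible finite subgroup of $\mathrm O(3)$ has a point stabilizer whose image in the abelianization has index at most $2$: take an axis of order $3$ in the tetrahedral cases and of order $4$ for the full group of the cube; in the other cases the abelianization has order at most $2$. The corresponding divisor is defined over a field $L$ with $d(L)\leqslant2d$. It is preserved by $A$, contrary to Lemma~\ref{l:inv}(2).

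So the Galois group maps into $\{\pm1\}$. Then $A$ is diagonal over an extension of degree at most $2$, and $|A|\leqslant w^3$. Hence $|G/A|>48$, so $G/A$ is icosahedral. Let $g\in G$ induce a rotation of order $5$ about a divisor $E$. Take an $\langle A,g\rangle$-minimal model of $E$ on which the boundary is an anticanonical cycle. The orbits of $g$ on the components of the cycle have length $5$. This rules out conic bundles, where the cycle has one or two horizontal components. So the model is a del Pezzo surface of degree $5$, and the cycle consists of five lines. The group $A$ preserves each of them, so it acts trivially on $E$. Thus $|G|\leqslant120w$, a contradiction.
\end{proof}

\begin{propos}\label{p:aut}
No projective variety $G$-birational to $X$ carries a faithful action of a nontrivial connected linear algebraic $K$-group normalized by $G$. In particular, $\Aut(\overline X)$ is finite.
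\end{propos}

\begin{proof}
Choose such a group $\Gamma$ of minimal dimension. After an equivariant resolution and the minimal model program, it acts on a Fano model. By Lemma~\ref{l:fib} it has an open orbit $O$. If $\dim\Gamma=3$, then $\Lambda^3\operatorname{Lie}\Gamma$ gives an invariant anticanonical divisor. So $\dim\Gamma>3$. Then $\Gamma$ is not commutative, and by minimality it is semisimple. Let $\Gamma_x$ be the stabilizer of a geometric point of $O$.

If $\Gamma_x$ is reductive, it acts faithfully on $T_xO$ and preserves the form induced by the Killing form. So $\dim\Gamma\leqslant6$, the type of $\Gamma$ is $A_1^2$, and $\Gamma_x^0$ is diagonal. The centralizer of $\Gamma$ in $\Aut(O)$ has order at most $2$. Modulo it, $G$ acts faithfully on the surface of Borel subgroups of $\Gamma$, contrary to Corollary~\ref{c:surf}(3).

Otherwise, by the Borel--Tits theorem, $\Gamma_x$ lies in a canonically defined proper parabolic subgroup. By Lemma~\ref{l:fib} it equals this subgroup. So $O$ is a flag variety, and by minimality $\Gamma$ has type $A_1^3$, $A_2$, $A_3$ or $B_2$.

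In type $A_1^3$, the Galois group is trivial or transitive on the factors, again by minimality. Lemma~\ref{l:conic} gives $|G|\leqslant6(2w)^3$ or $|G|\leqslant6U_6$, respectively.

For the other types, note that by minimality a nontrivial normal subgroup of $G$ lying in $\Gamma$ has finite centralizer in $\Gamma$. In type $A_3$ we have $G\subset\PGL_4(\CC)$. Either $G$ is primitive, or it permutes its blocks faithfully. Hence $|G|\leqslant25\,920$. In type $A_2$ the same argument applied to $G\cap\Gamma$ gives $|G|\leqslant720$. In type $B_2$ we have $G\subset\SO_5(\CC)$. If $G$ is irreducible, it is primitive or monomial, and $|G|\leqslant25\,920$. If it is reducible, its summands $V_i$ are orthogonal and pairwise non-isomorphic. Then $\prod\SO(V_i)$ is a proper $K$-subgroup normalized by $G$, so it is trivial and $|G|\leqslant16$.
\end{proof}

Put $V=H^0(\overline X,-K_X)$ and $n=\dim V$.

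\begin{propos}\label{p:map}
If $n>0$, then $n\geqslant8$, and the anticanonical map is birational onto a threefold $X'\subset\PP^{n-1}$ which is an intersection of quadrics.
\end{propos}

\begin{proof}
By Proposition~\ref{p:anti} and Lemma~\ref{l:delta}(3), we have $n\geqslant2$ and the system $\M=|-K_X|$ is mobile. We first argue as in~\cite{Al}. Let $(Y,\M_Y)$ be an equivariant terminal modification of $(X,\M)$. Then $K_Y+\M_Y+B\sim0$ for an invariant effective integral divisor $B$. If $B\neq0$, the equivariant $(K_Y+\M_Y)$-program ends with a Mori fiber space, which is a Fano model. On it the transforms of $B$ and $\M$ are both ample, contrary to Lemma~\ref{l:delta}(3). So $B=0$.

By~\cite[Lemma 1.22]{Al}, the system $\M_Y$ has only isolated base points, and its general member $S$ is smooth. It is a K3 surface, and $\M_Y$ cuts out on it a complete system without fixed components. By~\cite{SD}, this system is trivial, or composed with an elliptic pencil, or gives a double cover of a surface of minimal degree, or is birational. Let $X'$ be the anticanonical image of $X$.

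In the first case $n=2$, so $X$ is not Gorenstein. The image of $G$ in $\GL(V)$ has order at most $2wu\leqslant w^2$. The kernel acts symplectically on $S$ and has order greater than $576$. By~\cite{Mu} it is the group $M_{20}$, whose invariant Picard rank is $1$. But the image of $S$ in $X$ is singular at the non-Gorenstein points, so the invariant Picard rank is at least $2$.

In the second case $X'$ is a surface of minimal degree, and $G$ acts on it through a group of order at most $8w^2$. The kernel acts on a curve of genus one over $K(X')$. The translations act symplectically on $S$, so by~\cite{Ni} they form $\mu_4^2$ or a group of order at most $12$. If the kernel has order greater than $72$, it has order $96$. Then $\xi_{12}\in K$ by the Weil pairing and the action on differentials, so $w\geqslant30$. In either case its order is at most $6w$, contrary to~\eqref{e:big}.

If $X'$ is a threefold and $n\leqslant5$, then $X$ is birational to a double cover of $\PP^3$, a double cover of a quadric, or a quartic. Here Lemma~\ref{l:lin} contradicts~\eqref{e:big}, the type $(4,1)$ being excluded by Proposition~\ref{p:anti}. In the third case with $n\geqslant6$, the threefold $X'$ is a scroll or the cone over the Veronese surface. For a scroll, Lemma~\ref{l:fib} applied to $X'$ gives $|G|\leqslant2\cdot24w^3$. The vertex of the cone gives an invariant line in $V$.

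So the map is birational and $n\geqslant6$. By Proposition~\ref{p:aut}, the group of projective automorphisms of $X'$ is finite. If $n=6$, then $X'$ is the intersection of an invariant quadric $Q$ and a cubic, which we may choose invariant. If $Q$ has rank $3$, we get an invariant pencil of cubic surfaces. If it has rank $5$, we get an invariant line in $V$. If it has rank $4$, we get a fibration into plane cubics over a quadric surface. These cubics are smooth by Lemma~\ref{l:fib}, so $|G|\leqslant54\cdot8w^2$.

If $Q$ is smooth, a subgroup of index at most $2$ lies in $\PGL_4(\CC)$, acting on $\PP(\Lambda^2\CC^4)$. The weights of the cubic have degree $6$, so $|\bar Z|\leqslant6^{s-1}$ as in~\eqref{e:b}. Going through the five types, we get $|G|\leqslant51\,840$ unless there are two blocks with image $\A_5\times\A_5$. In that case the quadric and the cubic are invariant under the rotation group of the Coxeter group $H_4$. Its invariants of degree at most $3$ are $\SO_4$-invariant, which is impossible.

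Let $n\geqslant7$. If $X'$ is not an intersection of quadrics, the quadrics through it cut out a fourfold of minimal degree, see~\cite{SD,PCS}. This is a scroll or a cone over the Veronese surface, and gives an invariant fibration into cubic surfaces or conics, contrary to Lemma~\ref{l:fib}.

Finally, let $n=7$. Then $G$ acts on the net of quadrics through $X'$ by a group of order at most $8w^2$. Elements of the kernel lift to matrices $g$ preserving all three quadratic forms. The matrix $g-g^{-1}$ lies in the Lie algebra of the stabilizer of these forms, which is zero. So $g^2=1$, the kernel has order at most $64$, and $|G|\leqslant512w^2$.
\end{proof}

Assume that $n>0$. Let $P\in\overline X$ be a singular point of index $r$, and let $H\subset G$ be its stabilizer. A central extension $\tilde H$ of $H$ by $\mu_r$ acts faithfully on the cotangent space $T$ of the index one cover. Filter $V$ by the order of vanishing on the cover. Let $m_1\geqslant m_2\geqslant\dots$ be the orders of a compatible basis, and put
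$$M_0=1,\qquad M_t=2^tm_1\cdots m_t.$$

\begin{lemma}\label{l:key}
Let $T=T_1\oplus\dots\oplus T_s$. Let $\tilde Z\subset\tilde H$ be a subgroup that contains $\mu_r$ and acts on each $T_i$ by a character $\chi_i$, and put $Z=\tilde Z/\mu_r$.
\begin{enumerate}
\item One has $|Z|\leqslant\max\{M_{s-1},M_s/r\}$.
\item If $\prod\chi_i^{v_i}=1$ for some $0\neq v\in\ZZ^s$, then $|Z|\leqslant\max\{1,\|v\|/r\}\,M_{s-1}$.
\item If the cover is singular, then $\sum\max\{m_i-2,0\}\leqslant6$. So $M_1\leqslant16$, $M_2\leqslant100$ and $M_3\leqslant512$.
\item If the cover is smooth, then $m_1\leqslant12$. If moreover $r=2$, then $M_1\leqslant18$, $M_2\leqslant144$ and $M_3\leqslant1000$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a compatible basis $f_i$ of eigenvectors of $Z$. Let $p_i\in\ZZ_{\geqslant0}^s$ be the multidegree of a monomial in the initial form of $f_i$. Whenever $f_if_j$ and $f_kf_l$ occur in one $Z$-semi-invariant quadric through $X'$, the vector $p_i+p_j-p_k-p_l$ is a relation among the characters $\chi_1,\dots,\chi_s$.

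These relations generate a subgroup of finite index in the lattice $\Lambda$ spanned by the differences $p_i-p_j$. Otherwise an integral linear form would vanish on all of them without being constant on the $p_i$, and would define a one-dimensional torus acting on $X'$. Put $t=\operatorname{rk}\Lambda$. As $Z$ acts faithfully on $X'$, its order is at most the absolute value of any nonzero $t\times t$ minor formed by relations. If $t=s$, such a minor even bounds $|\tilde Z|$.

Each relation is the average of two doubled differences. So the minor is at most $2^t$ times a minor of $t$ independent differences. View these differences as the edges of a forest. Unimodular row operations turn them into vectors $p_i-p_j$ with distinct indices $i$, where $j$ is a vertex of smallest order in the component of $i$. Since $\|p_i-p_j\|\leqslant m_i$, inequality~\eqref{e:det} bounds the minor by $M_t$. This proves (1). For (2), if $t=s$, take $v$ as one of the rows.

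A singular cover has a divisor of log discrepancy $2$ over its closed point~\cite{Ma}, and a smooth one has a divisor of log discrepancy $3$. The cover is \'etale in codimension one, so Lemma~\ref{l:delta} applies to these valuations. In the first case $\sum(m_i-2)\leqslant0$, at most one $m_i$ equals $0$, and at most four equal $1$. This gives (3). In the second case $m_1\leqslant12$ and $\sum(m_i-3)\leqslant0$. If $r=2$, all $m_i$ are odd and at most three equal $1$, so $\sum\max\{m_i-3,0\}\leqslant6$.
\end{proof}

\section{Non-Gorenstein Fano threefolds}\label{s:nonG}

Suppose that $X$ is not Gorenstein. We use the classification of terminal singularities and the Riemann--Roch formula from~\cite[\S6, \S10]{Re}. Summing over the points $\frac1r(1,-1,b)$ of the basket, we have
\begin{equation}\label{e:RR}
-K_X\cdot c_2=24-\sum\Bigl(r-\frac1r\Bigr),\qquad n=\frac{(-K_X)^3}2+3-\sum\frac{b(r-b)}{2r}.
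\end{equation}

We now argue as in~\cite{Ka}. The tangent sheaf of $\overline X$ is semistable with respect to $-K_X$. Otherwise its maximal destabilizing subsheaf would be a $\GG$-invariant foliation with rationally connected leaves~\cite{KST}, contrary to Lemma~\ref{l:fib}. Bogomolov's inequality gives $(-K_X)^3\leqslant-3K_X\cdot c_2$, that is,
\begin{equation}\label{e:Bog}
n+\sum\beta\leqslant39,\qquad\text{where }\beta=\frac32\Bigl(r-\frac1r\Bigr)+\frac{b(r-b)}{2r}.
\end{equation}
For $r=2,3,4,6$ one has $\beta=\frac52,\frac{13}3,6,\frac{55}6$. For $r=5$ one has $\beta=\frac{38}5$ or $\frac{39}5$, and for $r\geqslant7$ one has $\beta>\frac{21}2$.

For a point $P\in\overline X$ of index $r>1$, let $L$ be its field of definition, $H\subset G$ its stabilizer, and $N$ the length of its $\GG$-orbit. Both $[L:K]$ and $[G:H]$ divide $N$. We call $P$ \emph{cyclic} if it is a cyclic quotient singularity.

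\begin{lemma}\label{l:loc}
\begin{enumerate}
\item If $r=2$, then $H\subset\GL_3(L)\times L^\times$, and $H\subset\GL_3(L)$ if $P$ is cyclic.
\item If $r\geqslant3$, then $H\subset\GL_2(L)\times(L^\times)^3$. If $P$ is cyclic, then $H$ is a central extension of a subgroup of $\PGL_2(L)$ by a subgroup of $(L^\times)^2$.
\item Every $2$-subgroup of $H$ has an abelian subgroup of index at most $2$. The group $H$ has no subquotient $\A_4\times\A_4$, no subquotient $\mu_2^4.\A_5$ with nontrivial action, and no subquotient $\mu_p^3\rtimes\mu_2^2$, where $p$ is an odd prime and $\mu_2^2$ acts by its three nontrivial characters.
\item One has $N\geqslant3$.
\end{enumerate}
\end{lemma}

\begin{proof}
The index one cover and the weight spaces of $\mu_r$ in $T$ can be defined over $L$. So $H$ embeds in the group of $L$-points of $C/\mu_r$, where $C$ is the centralizer of $\mu_r$ in $\GL(T)$. For $r=2$ the weight spaces have dimensions $(3)$ or $(3,1)$, and $\GL_3/\mu_2\simeq\GL_3$. For $r\geqslant3$ the group $C/\mu_r$ is split reductive of rank $\dim T$, and its derived subgroup is trivial or $\mathrm{SL}_2$. This gives (1) and (2).

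It follows that $H$ is an extension of a subgroup of $\SG_3$ by an abelian group, or a central extension of a primitive subgroup of $\PGL_2(\CC)$ or $\PGL_3(\CC)$. This implies (3). For (4), apply Lemma~\ref{l:inv}(2) to an $H$-equivariant plt blow-up of $P$ over $L$.
\end{proof}

\begin{lemma}\label{l:n0}
One has $n=0$.
\end{lemma}

\begin{proof}
Otherwise $n\geqslant8$. By~\eqref{e:Bog} the basket has at most $12$ points, and at most $7$ of them have index at least $3$. Apply Lemma~\ref{l:key} to blocks of $\tilde H$ in $T$. If $P$ is cyclic and $r=2$, the types $(1^3)$, $(2,1)$, $(3)$ give
$$|G|\leqslant12\cdot\max\{6\cdot500,\ 60\cdot72,\ 360\cdot9\}=51\,840.$$
If $P$ is cyclic and $r\geqslant3$, then $T$ is reducible, and
$$|G|\leqslant7\cdot\max\{2\cdot24^3/3,\ 60\cdot24^2/3\}=80\,640.$$

Let $P$ be non-cyclic, with $l\geqslant2$ points in its basket. Exactly one coordinate $x_4$ of the cover has weight not coprime to $r$. The equation of the cover contains $x_4^k$ with $k\leqslant2l-1$, and a monomial of degree at most $3$ in the other coordinates. This gives a relation $v$ with $\|v\|\leqslant2l$. Since $Nl\leqslant12$, we get
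$$|G|\leqslant12\cdot\max\{6\cdot512,\ 60\cdot100,\ 360\cdot16\}=72\,000.$$
Each case contradicts~\eqref{e:big}.
\end{proof}

We can now list the baskets. By~\eqref{e:RR} we have $\sum\frac{b(r-b)}{2r}>3$. Since $\frac{b(r-b)}{2r}\leqslant\frac18(r-\frac1r)$ for $r\geqslant3$, the basket contains points of index $2$. Let $n_2$ be their number. Every type of point that occurs does so at least three times. So~\eqref{e:Bog} leaves two possibilities. Either all points have index $2$ and $n_2\in\{13,14,15\}$, or there are $m$ further points, all of one index $r$, and $(r;m,n_2)$ is one of
\begin{equation}\label{e:list}
\begin{gathered}
(3;3,9),\ (3;3,10),\ (3;4,7),\ (3;4,8),\ (3;5,6),\ (3;6,5),\ (3;7,3),\\
(4;3,8),\ (5;3,5),\ (5;3,6),\ (5;4,3).
\end{gathered}
\end{equation}

\begin{lemma}\label{l:mixed}
None of the cases~\eqref{e:list} occurs.
\end{lemma}

\begin{proof}
Let $P$ have index $r\geqslant3$. Suppose first that $P$ is cyclic and $N=3$. Then $|H|\leqslant u(L)^2c(L)\leqslant16w^3$, contrary to~\eqref{e:big}. Here one uses $U_3=18$ for $d=2$, and $60\leqslant4w$ for $d\geqslant3$.

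So the points of index $r$ form one orbit. Unless we are in the case $(3;4,8)$, there is a point $P'$ of index $2$, with data $L'$, $H'$, $N'$, such that
$$(N,N')\in\{(3,5),(4,3),(4,7),(5,3),(5,6),(6,5),(7,3)\}$$
and one of $P$, $P'$ is cyclic. A root of unity lying in both $L$ and $L'$ lies in $K$. The group $H_1=H\cap H'$ has index at most $30$ in $G$.

If the image of $H_1$ in $\PGL_2(L)$ is polyhedral, the kernel is central of rank at most $2$. In the representations of Lemma~\ref{l:loc} it acts by $L$-valued and by $L'$-valued characters. So $|G|\leqslant30\cdot60u^2\leqslant450w^2$.

Otherwise $H_1$ has an abelian subgroup of index at most $2$, with invariant factors $e_1\mid e_2\mid e_3$. In each of the two representations at most one Galois orbit of its characters has length greater than $1$. Hence $\xi_{e_2}$ lies in $L$ and in $L'$. Moreover, $[K(\xi_{e_3}):K]$ divides $aN$ and $a'N'$ for some $a\leqslant2$ and $a'\leqslant3$, so it is at most $3$. Thus $|G|\leqslant60u^2U_3\leqslant30w^3$.

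It remains to treat $(3;4,8)$. Here $P$ has type $\frac13(1,1,2)$ and $N=4$. By Riemann--Roch, $(-K_X)^3=2/3$ and $h^0(-2K_X)=2$. Let $e$ be the order of the subgroup of $H$ represented by matrices $\operatorname{diag}(1,1,*)$. Then $e\mid u(L)$ and
$$12w^3<|H|\leqslant e\,u(L)\,c(L).$$
This forces $u(L)>2$, so $u(L)\leqslant2.6w$ and $c(L)\leqslant5.2w$. If $e\leqslant w$, then $e\,u(L)\leqslant\max\{2,\,2.6^2/3\}w^2$, which contradicts the displayed inequality. So $e>w$, and $\xi_e$ has degree $4$ over $K$.

A generator $g$ of this subgroup fixes pointwise a prime divisor $F\ni P$, with normal eigenvalue $\xi_e$. So $F$ has four conjugates $F_1=F,\dots,F_4$ fixed by $g$, and only $F$ passes through $P$. Let $s_1,s_2$ be an eigenbasis for $g$ in $H^0(\overline X,-2K_X)$, and put $j_i=2-v_F(s_i)$. The eigenvalues are $\xi_e^{j_i}$, up to simultaneous inversion, and they form a Galois invariant pair. We have $j_i\leqslant2$, and $j_1+j_2\geqslant0$ by Lemma~\ref{l:delta}. As $\xi_e$ has degree $4$, neither $j_i$ is $\pm1$, and the pairs $(2,2)$ and $(2,0)$ are impossible. Hence $j_1+j_2=0$.

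The same holds for each $F_i$, so $\operatorname{div}(s_1s_2)\geqslant4\sum F_i$. The left side has degree $8/3$, and $K_X^2\cdot F_i\geqslant1/6$ because $6K_X$ is Cartier and the singularities are isolated. So equality holds, and $4F\sim-4K_X$ near $P$. But the classes of these divisors in the local class group $\ZZ/3$ are $8$ and $16$.
\end{proof}

\begin{propos}\label{p:nonG}
Under assumption~\eqref{e:big}, the threefold $X$ is Gorenstein.
\end{propos}

\begin{proof}
Otherwise $2K_X$ is Cartier and $n_2=12+a$ with $a\in\{1,2,3\}$. Then $(-K_X)^3=a/2$ and $h^0(-2K_X)=a+2$. Let $\phi$ be the map given by $|-2K_X|$. If an invariant divisor class $D$ is numerically $-\mu K_X$, then $2K_X^2\cdot D=a\mu$ and $-2K_X\cdot D^2=a\mu^2$ are integers, so $\mu\in\ZZ$.

Suppose that the image of $\phi$ is a curve. Then the mobile part of $|-2K_X|$ is at least $a+1$ times a pencil $|D|$. So $a=1$ and $D\equiv-K_X$. But Riemann--Roch gives $h^0(D)\leqslant1+\frac14+\frac38<2$.

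Suppose that the image is a surface. Its degree is at least $a$. Let $C$ be a component of a general fiber, and let $D\equiv-\mu K_X$ be a general member of the mobile part containing $C$. Then $\mu\leqslant2$ and $t=-K_X\cdot C\leqslant\mu^2/2$. On the minimal resolution of the normalization of $D$, adjunction and the Hodge index theorem give $2g-2\leqslant t+t^2$, where $g$ is the geometric genus of $C$. By Lemma~\ref{l:fib}, $g\geqslant1$.

The subgroup $G_C$ acting trivially on the base of the Stein factorization preserves the divisor of degree $2t$ cut out by $|-2K_X|$ on the normalization of $C$. Point stabilizers are cyclic, of order at most $4g+2$ by Wiman's bound. If $t\leqslant3/2$, then $g\leqslant2$ and $|G|\leqslant30\cdot12w^2$. If $t=2$, then $g\leqslant4$ and the base is a surface of minimal degree, so $|G|\leqslant72\cdot8w^2$. Both bounds contradict~\eqref{e:big}.

So $\phi$ is generically finite, say of degree $\nu$. Let $\bar H\subset\bar G$ be the images of $H$ and $G$ in $\PGL_{a+2}(K)$. If $a=2$, then $\nu\leqslant8$, so $\bar G$ is $\mu_2^4.\SG_6$ or $\PSp_4(3)$ by Lemma~\ref{l:lin}(1). Every subgroup of index at most $14$ in these groups contains $\mu_2^4.\A_5$ or $\A_4\times\A_4$. This contradicts Lemma~\ref{l:loc}(3).

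Let $a=3$. The image is a hypersurface of degree $b\geqslant2$ with $\nu b\leqslant12$, so we are in case (b) or (c) of Lemma~\ref{l:lin}(2). Choose $P$ with $N$ odd. Then $\bar H$ has odd index at most $15$. Case (b) contradicts Lemma~\ref{l:loc}(3): the groups $\A_5\wr\mu_2$ and $\PSp_4(3)$ have no proper subgroups of such index, and a Sylow $2$-subgroup of $\mu_2^4.\SG_6$ has no abelian subgroup of index at most $2$.

In case (c) the group $\bar Z$ is nontrivial. If its order is even, it contains $\mu_2^4$, on which $\mu_2^2\subset\A_5$ acts by the regular representation. Again a Sylow $2$-subgroup has no abelian subgroup of index at most $2$. So let $p$ be an odd prime dividing $|\bar Z|$. The image of $\bar H$ meets $\A_5$ in a group containing some $\mu_2^2$. The group $\bar Z$ contains the irreducible representation $\mu_p^3$ of its normalizer $\A_4$. If the image of $\bar H$ does not contain $\A_4$, it already has index $15$, so $\bar Z\subset\bar H$. If it does, then $\mu_p^3\subset\bar H$ because $p^3>15$. In both cases $H$ has a subquotient $\mu_p^3\rtimes\mu_2^2$, which is excluded by Lemma~\ref{l:loc}(3).
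\end{proof}

\section{Gorenstein Fano threefolds}\label{s:G}

Now $X$ is Gorenstein, so $n>0$ and therefore $n\geqslant8$. We use Prokhorov's results on $G$-Fano threefolds~\cite{Pr1,Pr2,Pr3,Pr4}. They are stated for a finite group or for a Galois group. Their proofs use the group only through the condition on invariant divisor classes, and we apply them to $\GG$, as is done in~\cite{Za}.

\begin{lemma}\label{l:rho}
The group $\operatorname{Pic}(\overline X)$ is generated by $K_X$.
\end{lemma}

\begin{proof}
Suppose that $\rho(\overline X)>1$. By~\cite[Theorem 6.6]{Pr2}, see also~\cite[Table 1]{Za}, the threefold $\overline X$ is one of the following.

\emph{The flag threefold or $(\PP^1)^3$.} These are excluded by Proposition~\ref{p:aut}.

\emph{A double cover of $(\PP^1)^3$ or of a divisor of bidegree $(1,1)$ in $(\PP^2)^2$, or a member of the family 2-21 or 3-13.} The ramification divisor, respectively the sum of the exceptional divisors of the extremal contractions, is anticanonical. This contradicts Proposition~\ref{p:anti}.

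\emph{A divisor $\sum_{i=1}^ka_i(x)b_i(y)=0$ of bidegree $(2,2)$ in $(\PP^2)^2$, with $k$ minimal.} If $k=2$, the map $a_1/a_2$ contradicts Lemma~\ref{l:fib}. If $k\geqslant3$, the map $(b_1:\dots:b_k)$ is generically finite of degree at most $4$. Indeed, otherwise all the conics $b_i$ have a common singular point, and $X$ is singular along a plane. So the subgroup acting trivially on the first factor has order at most $4$. By Corollary~\ref{c:surf}(2), $|G|\leqslant8\cdot41w^2$.

\emph{An intersection of three divisors of bidegree $(1,1)$ in $(\PP^3)^2$.} The group $G$ acts on the net of these divisors, which is a form of $\PP^2$. The pairs of matrices preserving all three bilinear forms are the units of a finite-dimensional algebra. They form a connected group, which acts trivially on $X$ by Proposition~\ref{p:aut}. So $|G|\leqslant2\cdot41w^2$.

\emph{A divisor of multidegree $(1,1,1,1)$ in $(\PP^1)^4$.} In any coordinates the exponents of its equation affinely span $\QQ^4$, since no torus acts. A simplex with vertices in $\{0,1\}^4$ has normalized volume at most $3$. So diagonalizable subgroups have order at most $3$. Hence the subgroup preserving the factors has order dividing $3\cdot4^4$, and $|G|\leqslant18\,432$.

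Thus $\rho(\overline X)=1$. If the index is at least $3$, then $\Aut(\overline X)$ is infinite. Let the index be $2$. In degree $1$ we have $n=7$. In degree $2$ the ramification divisor of the double cover of $\PP^3$ is anticanonical. In degree $3$, inequality~\eqref{e:b} and the list of primitive groups give $|G|\leqslant3\cdot25\,920$, the worst type being $(4,1)$. In degree $4$, the last paragraph of the proof of Proposition~\ref{p:map} applies to the pencil of quadrics and gives $|G|\leqslant32c(K)$. In degree $5$ the threefold is smooth by~\cite[Theorem 1.7]{Pr1}, and $\Aut(\overline X)$ is infinite.
\end{proof}

The genus $g=n-2$ of $X$ is therefore one of $6,\dots,10,12$.

\begin{lemma}\label{l:smooth}
The threefold $X$ is singular, and $g\leqslant10$.
\end{lemma}

\begin{proof}
If $g=12$ and $X$ is singular, it has a single singular point by~\cite[Theorem 1.3]{Pr4}. This contradicts Lemma~\ref{l:inv}. So suppose that $X$ is smooth.

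Let $g=6$. By~\cite{DK}, either $X$ is a double cover with anticanonical ramification divisor, or it lies canonically in a form of the smooth quintic del Pezzo fourfold. The reductive quotient of the automorphism group of this fourfold is an extension of $\PGL_2$ by a one-dimensional torus~\cite{PV}. So $|G|\leqslant w\,c(K)$.

For $g\geqslant7$, the group $G$ acts faithfully on the Hilbert scheme of conics $S$, which is described in~\cite[Theorem 1.1.1, \S4.3]{KPS}. For $g=7$ it follows that $G$ acts faithfully on a curve of genus $7$, so $|G|\leqslant504$. For $g=8$ it acts faithfully on a smooth cubic threefold, so $|G|\leqslant9720$ by~\cite{WY}. For $g=9$ the surface $S$ is geometrically ruled over a curve of genus $3$, so $|G|\leqslant168c(K)$. For $g=12$ it is a form of $\PP^2$, and Corollary~\ref{c:surf}(2) applies.

For $g=10$ the surface $\overline S$ is abelian. The image of $G$ in $\GL(H^0(S,\Omega^1))$ has order at most $u\,c(K)$. The kernel acts by translations, hence freely on the universal conic. Nine conics pass through a general point of $X$, see~\cite{Ta}. So the pullback of $-K_X$ to the universal conic has self-intersection $162$. It descends to the free quotient, so the kernel has order at most $162$. Thus $|G|\leqslant162u\,c(K)\leqslant48w^3$.
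\end{proof}

For a singular point $P$, let $\mu_P$ be its Milnor number. Let $E_P$ be the exceptional divisor of a log resolution, and let $\sigma_P\geqslant0$ be $b_2(E_P)$ minus the number of components of $E_P$. Put $\lambda_P=(\mu_P+\sigma_P)/2$. Then $\lambda_P\geqslant1$, with equality for a node. The next lemma refines Namikawa's estimate~\cite{Na} by a count of moduli of K3 sections, as in~\cite{Be}.

\begin{lemma}\label{l:count}
For $g=6,7,8,9,10$ one has $\sum\lambda_P\leqslant22,18,15,12,10$, respectively.
\end{lemma}

\begin{proof}
We work over $\CC$. Put $r=\operatorname{rk}\Cl(X)=b_4(X)$. Let $\tilde X\to X$ be a log resolution with exceptional divisor $E$, and let $2h'$ be the dimension of the image of $H^3(X)$ in $H^3(\tilde X)$. The exact sequence of the resolution gives $b_3(X)=2h'+\sum\sigma_P-(r-1)$. A smoothing of $X$ exists by~\cite{Na}, and its Hodge number $h=h^{1,2}$ equals $10,7,5,3,2$, respectively. The sequence of vanishing cycles gives $\sum\mu_P=2h-b_3(X)+r-1$. Hence
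$$\sum\lambda_P=h-h'+r-1.$$

By~\cite{GKKP}, the sheaf $T_X(K_X)$ is the direct image of $\Omega^2_{\tilde X}$. So $H^1(T_X(K_X))$ consists of classes in $H^{2,1}(\tilde X)$ that vanish on all components of $E$. As $H^3(E)$ is pure, these classes come from $H^3(X)$. Thus $h^1(T_X(K_X))\leqslant h'$. Since $H^0(T_X)=0$, a general $S\in|-K_X|$ satisfies $h^0(T_X|_S)\leqslant h'$.

It follows that the Kodaira--Spencer map of $|-K_X|$ at $S$ has rank at least $g+1-h'$. Its image annihilates $\Cl(X)$, which embeds in $\operatorname{Pic}(S)$ by~\cite{RS}. So this rank is at most $20-r$, and $\sum\lambda_P\leqslant18+h-g$.
\end{proof}

\begin{propos}\label{p:sing}
The stabilizer $H$ of a singular point $P$ satisfies $|H|\leqslant b_n\lambda_P$, where
$$(b_8,\dots,b_{12})=(3770,\ 4608,\ 5529,\ 6912,\ 8294).$$
\end{propos}

\begin{proof}
Choose local coordinates in which $H$ is linear and the equation is $q+f$. Here $q$ is a nondegenerate quadratic form in some of the variables, and $f$ has order at least $3$ in the others. We apply Lemma~\ref{l:key} to suitable decompositions of $T$.

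\emph{Let $q$ have rank $1$.} Then $\lambda_P\geqslant4$. The cubic part of $f$ is nonzero, which gives a relation with $\|v\|=3$. Take blocks in the three variables of $f$. For the type $(3)$, the projective image preserves a cubic, so it has order at most $216$. For the type $(2,1)$, the image on the larger block is not $\A_5$. Otherwise $f$ would depend on one variable up to order $11$, and $P$ would not be terminal. Hence
$$|H|\leqslant3\max\{6\cdot512,\ 24\cdot100,\ 216\cdot16\}<4b_8.$$

\emph{Let $q=xy$.} Let $k\geqslant3$ be the order of $f$. Then $\lambda_P\geqslant(k-1)^2/2$, and there is a relation with $\|v\|=k$. Let $B$ be the projective image of $H$ on the variables of $f$. If $B$ is cyclic or dihedral, then $|H|\leqslant4\cdot512k$. If $B$ is $\A_4$, $\SG_4$ or $\A_5$, then $k$ is at least $4$, $6$ or $12$, respectively. So $|H|\leqslant2|B|\cdot100k\leqslant1200k(k-1)$. Both bounds are below $b_8\lambda_P$.

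\emph{Let $q$ have rank $3$.} Let $k\geqslant3$ be the order of $f$, so that $k\leqslant3\lambda_P$. If the image of $H$ on the conic $q=0$ is polyhedral, the decomposition $3+1$ gives $|H|\leqslant60\cdot16k\leqslant2880\lambda_P$. Otherwise a subgroup of index at most $2$ is diagonal and preserves $xy+z^2$ up to a scalar, so $|H|\leqslant2\cdot1024$.

\emph{Let $P$ be a node.} Let $Q\simeq\PP^1\times\PP^1$ be the projectivized tangent cone. By~\cite[Theorems 1.1, 2.2]{Pr3}, the divisor $-K_X$ is very ample and $X$ contains no planes. Let $I\subset H^0(Q,\mathcal O(2,2))$ be the space of quadratic terms of the sections in $V$ that vanish to order at least $2$. Since $X$ is an intersection of quadrics, it contains the cone over the base locus of $I$ in $Q$. So this base locus contains no line, and in particular $I\neq0$. The number of indices $i$ with $m_i\geqslant3$ is
$$l=n-5-\dim I.$$
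The scalars in $H$ form a group of order at most $16$. Let $B_1$ and $B_2$ be the images, on the two factors of $Q$, of the subgroup of $H$ preserving the rulings.

Suppose that both are polyhedral. Since $\dim I\leqslant7$, the representation $H^0(Q,\mathcal O(2,2))$ is reducible. So the subgroup of $\Aut(Q)$ coming from $H$ and acting on the first factor alone does not contain $\A_4$. It is therefore trivial, or it is $\mu_2^2$ and $|B_2|\leqslant24$. Hence $|H|\leqslant16\cdot2\cdot96=3072$.

Suppose that only $B_1$ is polyhedral. A subgroup of index at most $2$ preserves a decomposition $2+2$ of $T$, so $|H|\leqslant2|B_1|M_2$. For this subgroup, the graded piece of $V$ of order $k$ is a sum of twisted constituents of $\operatorname{Sym}^k\CC^2$. In particular $\dim I\geqslant3$ and $l\leqslant n-8$. If $|B_1|\leqslant24$, then $|H|\leqslant48\cdot64$ for $n\leqslant9$, and $|H|\leqslant4800$ otherwise. If $B_1=\A_5$, then $\operatorname{Sym}^4\CC^2$ is irreducible, and all constituents for $5\leqslant k\leqslant8$ have dimension at least $3$. So $m_1\leqslant3$ by Lemma~\ref{l:key}(3). Hence $|H|\leqslant1920$ for $n=8$, and $|H|\leqslant4320$ otherwise.

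Suppose that neither is polyhedral. Then $H$ preserves a quadrilateral of lines on $Q$, and the subgroup $Z$ fixing its vertices has index dividing $8$. The equation $xy-zt$ gives $|Z|\leqslant2M_3$. This is at most $128$, $512$, $800$, $1024$ for $l=0$, $l=1$, $l=2$, $l\geqslant3$, respectively. If $[H:Z]\leqslant4$, we are done because $l\leqslant n-6$. If $[H:Z]=8$ and $\dim I\geqslant4$, we are done because $l\leqslant n-9$.

Finally, let $[H:Z]=8$ and $\dim I\leqslant3$. The weights of the torus of $Q$ on $H^0(Q,\mathcal O(2,2))$ are $(i,j)\in\{-1,0,1\}^2$, and $H/Z$ acts on them by the symmetries of the square. The monomial of weight $(0,0)$ vanishes on the quadrilateral, so the restriction to $Z$ of some other weight $(i,j)$ occurs in $I$. Its orbit under $H/Z$ has length at most $2$, so it is fixed by the central symmetry. Therefore $(2i,2j)$ and $(-2j,2i)$ are trivial on $Z$. The image of $Z$ in $\Aut(Q)$ has order at most $8$, and $|H|\leqslant1024$.
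\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Assume~\eqref{e:big} and pass to a Fano model. By Proposition~\ref{p:nonG} and Lemmas~\ref{l:rho} and~\ref{l:smooth}, it is a singular Gorenstein Fano threefold of index $1$ and genus $6\leqslant g\leqslant10$. Lemma~\ref{l:count} and Proposition~\ref{p:sing} give $|G|\leqslant b_n\sum\lambda_P\leqslant82\,944$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The upper bounds follow from Theorem~\ref{th:main}. In (1), the only field of degree at most $3$ containing $\sqrt5$ is $\QQ(\sqrt5)$, and its purely transcendental extensions are formally real. In (2), apply the theorem with $2$ in place of $d=1$, and with $4$ in place of $d=2,3$.

If a group $F$ acts faithfully on a conic $C$, then $F\wr\SG_3$ acts faithfully on $C^3$ and has order $6|F|^3$. The dihedral group of order $2w_d$ acts on $\PP^1$ over $\QQ(\xi_{w_d}+\xi_{w_d}^{-1})$, a field of degree at most $d$. On the conic $x^2+y^2+z^2=0$, the group $\SG_4$ acts over $\QQ$, and $\A_5$ acts over $\QQ(\sqrt5)$. These examples attain all the stated values.
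\end{proof}

\appendix
\section{Estimates for the Euler function}\label{s:app}

\begin{lemma}\label{l:U}
Inequalities~\eqref{e:U} hold for every $d\geqslant2$.
\end{lemma}

\begin{proof}
Put $U(y)=\max\{n\mid\varphi(n)\leqslant y\}$ and $x=2d$. Since $\varphi(mq)\leqslant m\varphi(q)$, we have $U(x)\geqslant q\lfloor x/\varphi(q)\rfloor$ for every $q$. In particular $w\geqslant2U_1$. It is enough to prove that
$$U(3x/2)\leqslant2U(x),\qquad U(2x)\leqslant2.6\,U(x),$$
as the bounds for $U_6$ and $U_{12}$ follow on replacing $d$ by $2d$ and $4d$. Let $y$ be $3x/2$ or $2x$.

Let $x\geqslant288$. Take the largest prime $p$ such that $\varphi(pq)\leqslant2x$, where $q$ is the product of the primes below $p$. Then $p\geqslant11$ and $x/\varphi(q)\geqslant6$. A number $n$ with $\varphi(n)\leqslant2x$ has no more prime divisors than $pq$. Therefore
$$\frac{U(y)}y\leqslant\frac{11}{10}\cdot\frac q{\varphi(q)}\leqslant\frac{11}{10}\cdot\frac76\cdot\frac{U(x)}x<1.3\,\frac{U(x)}x.$$

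Let $60\leqslant x<288$. Taking $q=30$, we get $U(x)\geqslant\frac{15}4(x-6)\geqslant\frac{27}8x$. If $\varphi(n)\leqslant y$, then either $n\leqslant\frac{35}8y$, which suffices as $35/27<1.3$, or $n=2310$. In the latter case $y=2x\geqslant480$ and $U(x)\geqslant900$.

For $x<60$ one reads the inequalities off the jumps of $U$ on the interval $[4,119]$:
$$
\begin{array}{c|*{15}{c}}
y&4&6&8&12&16&20&24&32&36&40&48&64&72&80&96\\\hline
U(y)&12&18&30&42&60&66&90&120&126&150&210&240&270&330&420
\end{array}
$$
\end{proof}

\end{document}
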